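\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{tikz}
\usepackage{hyperref}

\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\At}{\widetilde{A}_2}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Odd}{\operatorname{Odd}}
\newcommand{\Even}{\operatorname{Even}}
\newcommand{\Av}{\operatorname{Av}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{que}[thm]{Question}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\begin{document}
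\title[Non-diffuseness of building lattices]{Non-diffuseness of lattices on Euclidean buildings of type $\widetilde{A}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group acting properly and cocompactly on a thick Euclidean
building of type $\At$ is never diffuse. Equivalently, it carries no locally
invariant order; in particular it is not left-orderable. The building may be
exotic, in which case there is no ambient algebraic group. The theorem is
deduced from a density statement for sets of vertices which, together with
any vertex $x$, contain $\gamma x$ or $\gamma^{-1}x$ for every group
element~$\gamma$. Its proof combines a spectral gap for the action on the
projective plane at infinity with a construction of group elements which
shorten a geodesic, as do their inverses. For classical buildings one obtains
finitely presented torsion-free linear groups with no diffuse subgroup of
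finite index.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A group $\Gamma$ is \textit{diffuse} if every non-empty finite set
$F\subseteq\Gamma$ has an \textit{extremal point}, that is, an element
$x\in F$ such that no $\gamma\neq1$ satisfies both $\gamma x\in F$ and
$\gamma^{-1}x\in F$. Bowditch~\cite{Bow} introduced this notion as a geometric
way of checking the \textit{unique product property} (=\textit{UPP}). Linnell
and Witte Morris~\cite{LWM} showed it to be equivalent to the existence of a
\textit{locally invariant order}, i.e., a total order $\prec$ on~$\Gamma$ with
\begin{align}\label{E:LIO}
x\prec\gamma x \quad\text{or}\quad x\prec\gamma^{-1}x
\qquad\text{for all } x,\gamma\in\Gamma,\ \gamma\neq1.
\end{align}
One has the implications
\[
\text{left-orderable}\ \Longrightarrow\ \text{diffuse}\ \Longrightarrow\
\text{UPP}\ \Longrightarrow\ \text{Kaplansky's unit conjecture}.
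\]
Gardam~\cite{Gar} found a torsion-free group violating the last property. It
is thus natural to ask where the familiar torsion-free groups stand in this
chain.

Among lattices in non-positive curvature, two families are well understood up
to finite index:
\begin{itemize}
\item Residually finite hyperbolic groups, and in particular cocompact
lattices of \textit{rank one}, are virtually diffuse. This is due to
Bowditch~\cite{Bow}, after work of Delzant~\cite{Del} on the UPP. Kionke and
Raimbault~\cite{KR} treated the non-uniform lattices in $\mathrm{SO}(n,1)$,
$\mathrm{SU}(n,1)$, and $\mathrm{Sp}(n,1)$.
\item \textit{Bieberbach groups} are virtually abelian, hence virtually
diffuse. They are diffuse precisely when they are locally
indicable~\cite{LWM,KR}.
\end{itemize}

In higher rank, most attention has gone to left orders. They were ruled out by
Witte~\cite{Wit} for the finite index subgroups of $\mathrm{SL}_n(\Z)$,
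$n\geqslant3$, by Deroin and Hurtado~\cite{DH} for all irreducible lattices in
higher rank semisimple Lie groups with finite center, and by Witte
Morris~\cite{WM} in the $p$-adic setting. These proofs use the action on the
line that comes with a left order. A locally invariant order provides no such
action: Dunfield's appendix to~\cite{KR} exhibits a diffuse group which is not
left-orderable. The proofs also rely on the ambient algebraic group.

The Euclidean buildings of type $\At$ are a rich source of higher rank lattices
for which this group is missing. Besides the \textit{classical} ones, attached
to $\mathrm{PGL}_3$ over local division algebras, there are many
\textit{exotic} buildings admitting cocompact lattices; see for
instance~\cite{CMSZ,Ess}. Bader, Caprace, and L\'ecureux~\cite{BCL} proved that
the lattices of exotic buildings are not linear. For one torsion-free
$\At$-lattice, Gardam found finite sets witnessing the failure of the UPP;
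see~\cite{MS} for a verification. Such a computation does not cover other
lattices, nor the finite index subgroups of this one.

We settle the question of diffuseness for the whole class: \textit{no group
acting properly and cocompactly on a thick locally finite building of type
$\At$ is diffuse} (Theorem~\ref{T:Main}). In particular none of these groups,
classical or exotic, is virtually diffuse or virtually left-orderable. The
torsion-free ones have no non-trivial diffuse quotient
(Corollary~\ref{C:Quotients}).

Kionke and Raimbault \cite[Question~2]{KR} asked for torsion-free residually
finite groups, finitely generated or finitely presented, which are not
virtually diffuse, and singled out the case of linear groups. Finitely
generated examples were given by Ng~\cite{Ng}; see also Bengi and
Wise~\cite{BW}. Classical buildings yield finitely presented linear ones
(Corollary~\ref{C:Linear}).

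Instead of orders, we study the sets $C$ of vertices such that $x\in C$ forces
$\gamma x\in C$ or $\gamma^{-1}x\in C$ for every $\gamma$. We follow the
density of such a set in the spheres around a base vertex. A spectral gap on
the projective plane at infinity (Theorem~\ref{T:Gap}) shows that a small
density on one sphere forces a definite density on a sphere nearby
(Theorem~\ref{T:Ampl}). Next we construct \textit{folds}, configurations in
which $\gamma$ and $\gamma^{-1}$ both shorten a geodesic by a large amount
(Proposition~\ref{PR:Folds}). They transfer density to a much smaller sphere,
at the cost of a factor close to~$2$ (Theorem~\ref{T:Descent}). Alternating
the two operations, one finds an element of $C$ in a ball whose radius does
not depend on~$C$ (Theorem~\ref{T:Dense}).

Apart from standard facts on buildings, the arguments use only random walks,
finite martingales, and the axioms of a projective plane.

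\section{Diffuse groups and persistent sets}\label{S:Persistent}

This section isolates the only consequence of diffuseness that we need.

\begin{defn}
For subsets $C,D$ of a $\Gamma$-set, we write $C\rightsquigarrow D$ if, for all
$x\in C$ and $\gamma\in\Gamma$, at least one of $\gamma x$, $\gamma^{-1}x$ lies
in~$D$. The set $C$ is called \emph{persistent} if $C\rightsquigarrow C$.
\end{defn}

\begin{example}
For $\Z$ acting on itself, half-lines and complements of intervals are
persistent.
\end{example}

\begin{rem}\label{R:Permanence}
Images and preimages of persistent sets under equivariant maps are persistent.
A persistent set remains so when the action is restricted to a subgroup. For an
isometric action, the $r$-neighborhood $C^{[r]}$ of a persistent set $C$ is
persistent.
\end{rem}

\begin{lem}\label{L:Avoid}
In a non-trivial diffuse group, every finite set is disjoint from some
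non-empty persistent set.
\end{lem}

\begin{proof}
We recall from~\cite{LWM} how to get an order satisfying~\eqref{E:LIO}. Given a
finite set $S\subseteq\Gamma$, remove extremal points from it one at a time,
and declare the points removed earlier to be larger. Then~\eqref{E:LIO} holds
whenever $x$, $\gamma x$, and $\gamma^{-1}x$ lie in~$S$. The space of total
orders on $\Gamma$ being compact, some total order satisfies~\eqref{E:LIO}
everywhere. Now let $y$ be the largest element of a given non-empty finite set.
By~\eqref{E:LIO}, the set $\{x : y\prec x\}$ is non-empty and persistent.
\end{proof}

\section{Triangle buildings}\label{S:Buildings}

Fix a thick locally finite building $X$ of type $\At$, with its complete system
of apartments; see~\cite{AB} for background. Let $V$ be its vertex set and $d$
the graph distance on~$V$. Each vertex has a type in $\Z/3\Z$. The neighbors of
a vertex $x$ of type $i$ are called \emph{points at~$x$} if they have type
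$i+1$, and \emph{lines at~$x$} if they have type $i-1$. They form a projective
plane, whose order $q\geqslant2$ does not depend on~$x$. We put
\[ Q=q^2+q+1. \]
The chambers at $x$ are the flags of this plane. Two flags $(b,l)$ and
$(b',l')$ are \emph{opposite} if $b\notin l'$ and $b'\notin l$. Each flag has
$q^3$ opposites. Reversing the types exchanges points and lines, so every
statement below has a \emph{dual}.

\begin{defn}
Let $x,y\in V$. Choose a sector based at $x$ and containing~$y$; its initial
chamber is called a \emph{direction} from $x$ to~$y$. Let $e$ and $f$ be the
edge vectors leading from $x$ to the point and to the line of this chamber, and
write $y=x+me+nf$. The pair $\sigma(x,y)=(m,n)\in\N^2$ is the \emph{shape}
of~$(x,y)$. It is \emph{regular} if $m,n\geqslant1$. In this case the direction
is unique, and is denoted by~$c_x(y)$.
\end{defn}

The shape does not depend on the sector, and $\sigma(y,x)=(n,m)$. The vertices
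$x+ie+jf$ with $0\leqslant i\leqslant m$, $0\leqslant j\leqslant n$ form the
\emph{parallelogram} of $x$ and~$y$. It lies in every apartment containing
them.

\begin{notation}
Elements of $\Z^2$ are compared coordinatewise, and $|\cdot|$ denotes their sup
norm. For $\lambda\in\N^2$ we write
\[
S_\lambda(x)=\{y\in V:\sigma(x,y)=\lambda\},\qquad
A_\lambda f(x)=\frac1{|S_\lambda(x)|}\sum_{y\in S_\lambda(x)}f(y).
\]
\end{notation}

We will use the following classical facts.

\begin{enumerate}
\item[(B1)] Two chambers at a vertex have a common opposite. Two sectors with
the same base vertex and opposite initial chambers lie in a common apartment.
Given a chamber and a vertex at infinity, some apartment contains the former
and has the latter in its boundary. See \cite{AB,Parreau}.
\item[(B2)] The number $|S_\lambda(x)\cap S_\mu(z)|$ depends only on $\lambda$,
$\mu$, and $\sigma(x,z)$. If $\sigma(x,z)=\lambda+\mu$, then exactly one vertex
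$v$ satisfies $\sigma(x,v)=\lambda$ and $\sigma(v,z)=\mu$, and it lies in the
parallelogram of $x$ and~$z$. See \cite{CM,Par1,Par2}.
\item[(B3)] The vertices at infinity form a projective plane. The ray from $x$
to a point $\xi$ of this plane passes through vertices
$\xi_m(x)\in S_{(m,0)}(x)$, and the ray to a line $\ell$ through vertices
$\ell_m(x)\in S_{(0,m)}(x)$. If $\xi$ lies on~$\ell$, then these two rays bound
a sector. See \cite[Chapter~11]{AB}.
\end{enumerate}

By (B2), any product of the operators $A_\lambda$ is a convex combination of
them.

\begin{lem}\label{L:Shapes}
\begin{enumerate}
\item\label{I:Add} Suppose that some direction from $v$ to $x$ is opposite to
some direction from $v$ to~$z$. Then $\sigma(x,z)=\sigma(x,v)+\sigma(v,z)$. If
moreover $\sigma(v,z)$ is regular, then $c_z(x)=c_z(v)$.
\item\label{I:Conv} Conversely, if $\sigma(x,z)=\sigma(x,v)+\sigma(v,z)$ with
both terms regular, then $c_v(x)$ and $c_v(z)$ are opposite.
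\item\label{I:Lip} For adjacent $y,y'$ one has
$|\sigma(x,y)-\sigma(x,y')|\leqslant1$. If both shapes are regular, then
$c_x(y)=c_x(y')$.
\end{enumerate}
\end{lem}

\begin{proof}
Each assertion is read off in a single apartment. It is provided by (B1) for
the first one, and by (B2) for the second. For the third, take an apartment
containing $x$ and the edge~$yy'$.
\end{proof}

\begin{lem}\label{L:Product}
One has $A_{(m,0)}A_{(0,n)}=\sum_{k\geqslant0}w_kA_{(m-k,n-k)}$, where the
weights $w_k\geqslant0$ have sum $1$ and satisfy
$\sum_{k\geqslant j}w_k\leqslant4^{-j}$.
\end{lem}

\begin{proof}
Choose $y\in S_{(m,0)}(x)$, and then $z\in S_{(0,n)}(y)$, uniformly at random.
Let $k$ be the length of the common part of the segments from $y$ to $x$ and
from $y$ to~$z$. Each step of the second segment is uniform among at least
$q^2$ possibilities, so $k\geqslant j$ has probability at most $4^{-j}$. If
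$k<\min(m,n)$, then the segments branch along two distinct lines at some
vertex, and distinct lines belong to opposite flags.Lemma~\ref{L:Shapes}\eqref{I:Add} yields $\sigma(x,z)=(m-k,n-k)$. This also
holds when $k=\min(m,n)$.
\end{proof}

We now turn to the set $\Omega$ of points at infinity. A sequence
$x_0,x_1,\ldots$ is a ray to an element of $\Omega$ if and only if each
$x_{j+1}$ is a point at $x_j$ which, for $j\geqslant1$, is not on the
line~$x_{j-1}$. There are $Q$ choices for $x_1$, and $q^2$ for each later
vertex. Making them uniformly, one gets a probability measure $\nu_{x_0}$
on~$\Omega$, under which $\xi_m(x_0)$ is uniform in $S_{(m,0)}(x_0)$. For a
point $y$ at $x$, put
\[ \Omega_{xy}=\{\xi\in\Omega:\xi_1(x)=y\}, \]
and let $\nu_{xy}$ be the normalized restriction of $\nu_x$ to this set.

\begin{defn}
A \emph{strip} is a sequence of vertices $u_0,u_1,\ldots$ such that, for
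all~$i$, the vertex $u_{i+1}$ is a line at $u_i$, the vertices
$u_i,u_{i+1},u_{i+2}$ span a chamber, and $u_{i+3}\neq u_i$
(Figure~\ref{P:Strip}). The triples $(u_0,u_1,u_2)$ that begin a strip are
called \emph{pointed chambers}.
\end{defn}

\begin{figure}[h]
\centering
\begin{tikzpicture}[xscale=1.5,yscale=1.3]
\fill[gray!25] (0,0)--(0.5,1)--(1,0)--cycle;
\draw[thick,->] (0,0)--(4.2,0);
\draw[thick,->] (0.5,1)--(4.2,1);
\draw (0,0)--(0.5,1)--(1,0)--(1.5,1)--(2,0)--(2.5,1)--(3,0)--(3.5,1);
\foreach \x/\i in {0/0,1/2,2/4,3/6} \node[below] at (\x,0) {$u_{\i}$};
\foreach \x/\i in {0.5/1,1.5/3,2.5/5,3.5/7} \node[above] at (\x,1) {$u_{\i}$};
\node at (4.5,0.5) {$\xi$};
\end{tikzpicture}
\caption{A strip and its two rays.}\label{P:Strip}
\end{figure}

The even terms of a strip form a ray. Indeed, at the vertex $u_2$ the lines
$u_0$ and $u_3$ meet only in the point $u_1$, so the point $u_4$ of the line
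$u_3$ is not on~$u_0$. The odd terms form a ray too, with the same endpoint.

Conversely, let $(x_j)$ be a ray and $(x_0,u_1,x_1)$ a pointed chamber. They
extend to a unique strip with $u_{2j}=x_j$, namely by the rule
\begin{align}\label{E:Strip}
u_{2j+1}=\text{the line at $x_j$ through the points $u_{2j-1}$ and $x_{j+1}$.}
\end{align}
Thus $\Omega_{u_0u_2}$ is identified with the set of strips beginning with
$(u_0,u_1,u_2)$, and $x_0,\ldots,x_j$ carry the same information as
$u_0,\ldots,u_{2j}$. Under $\nu_{u_0u_2}$, each new vertex of the strip is
therefore uniform among its $q$ possible values.

\begin{lem}\label{L:Rays}
Let $x,x'$ be adjacent vertices.
\begin{enumerate}
\item\label{I:Fellow} The vertices $\xi_m(x)$ and $\xi_m(x')$ are adjacent for
all $\xi\in\Omega$, $m\geqslant0$.
\item\label{I:RN} One has $\nu_{x'}\geqslant q^{-2}\nu_x$.
\item\label{I:Harm} The measure $\nu_x$ is the average of the $\nu_{x'}$ over
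the $2Q$ neighbors of~$x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y$ be a point at~$x$, so that $x$ is a line at~$y$. If $\xi_1(y)$ is not
on this line, then the ray from $x$ to $\xi$ passes through~$y$, and on the set
of such $\xi$ one has $\nu_y=q^2\nu_x$. Otherwise the rays from $y$ and from
$x$ are the two sides of a strip beginning with $(y,x,\xi_1(y))$, and on the
set of such $\xi$ one has $\nu_x=q\nu_y$. This gives the first two assertions.

It also shows that, for a given $\xi$, the derivatives $d\nu_{x'}/d\nu_x$ add
up to $q^2+(Q-1)q^{-1}=Q$ over the points $x'$ at~$x$, and to
$(q+1)q+q^2q^{-2}=Q$ over the lines.
\end{proof}

\section{A spectral gap at infinity}\label{S:Gap}

From here until Theorem~\ref{T:Dense} inclusive, $\Gamma$ is a group of
type-preserving automorphisms of $X$ acting freely on~$V$, with $N<\infty$
orbits. We fix a base vertex $o$ of type~$0$. All constants may depend on $X$,
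$\Gamma$, and~$o$.

\begin{notation}
Let $P=\frac12A_{(0,0)}+\frac14A_{(1,0)}+\frac14A_{(0,1)}$ be the lazy simple
random walk on~$V$. Its $r$-step transition probabilities are denoted by
$p_r(x,x')$, and $p=p_1$. For a $\Gamma$-invariant function $f$ on
$V\times\Omega$, put
\[
\int f=\frac1N\sum_{x\in\Gamma\backslash V}\int_\Omega f(x,\xi)\,d\nu_x(\xi),
\qquad Pf(x,\xi)=\sum_{x'}p(x,x')f(x',\xi).
\]
The real $\Gamma$-invariant functions with $\int f^2<\infty$ form a Hilbert
space~$\Hil$.
\end{notation}

Since the action is free, a sum over the orbits of pairs $(x,x')$ can be
computed by letting either $x$ or $x'$ run over $\Gamma\backslash V$.
Lemma~\ref{L:Rays}\eqref{I:Harm} then gives $\int Pf=\int f$.

\begin{thm}\label{T:Gap}
There is a constant $\kappa<1$ such that $\|Pf\|\leqslant\kappa\|f\|$ for all
$f\in\Hil$ with $\int f=0$.
\end{thm}

The proof is a combinatorial counterpart of the classical argument for relative
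property~(T) of $\mathrm{SL}_2$ acting on the plane, in the form given by
Burger~\cite{Bur}. Martingale differences replace the Fourier transform. For
other estimates transferred from algebraic groups to exotic buildings through
incidence geometry, see~\cite{LSW}.

\begin{proof}
Consider the quadratic form
\[
\En(f)=\frac12\int\sum_{x'}p(x,x')\bigl(f(x,\xi)-f(x',\xi)\bigr)^2 .
\]
Since $p(x,x)=\frac12$, one has
\begin{align}\label{E:Energy}
\|f\|^2-\|Pf\|^2=\int\bigl(P(f^2)-(Pf)^2\bigr)\geqslant\En(f).
\end{align}
It thus suffices to bound $\|f\|^2$ by a multiple of $\En(f)$ when $\int f=0$.
Let $\bar f(x,\xi)$ be the mean of $f(x,\cdot)$ over $\Omega_{x\xi_1(x)}$. The
main point is the inequality
\begin{align}\label{E:Poincare}
(\sqrt q-1)^2\,\|f-\bar f\|^2\leqslant 8Q\,\En(f).
\end{align}

Take a pointed chamber $c=(u_0,u_1,u_2)$, and a function $g$ in
$L^2(\Omega_{u_0u_2},\nu_{u_0u_2})$. For $i\geqslant3$, let $D^c_ig$ be the
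conditional expectation of $g$ given the vertices $u_0,\ldots,u_i$ of the strip
beginning with~$c$, minus that given $u_0,\ldots,u_{i-1}$. The $D^c_i$ are
mutually orthogonal projections. Put
\[
\Odd_c(g)=\sum_{i\text{ odd}}\|D^c_ig\|^2,\qquad
\Even_c(g)=\sum_{i\text{ even}}\|D^c_ig\|^2 .
\]
These two numbers add up to the variance $\Var(g)$. We claim that
\begin{align}\label{E:Bessel}
\sum\nolimits_c\Odd_c(g)\leqslant\Var(g),
\end{align}
where $c$ runs over the $q+1$ pointed chambers with given $u_0$ and~$u_2$.

By Bessel's inequality, it is enough to check that $D^c_{2j+1}$ and
$D^{c'}_{2k+1}$ have orthogonal ranges for $c\neq c'$. Write $(x_j)$ for the
ray from~$u_0$. A function in the range of $D^c_{2j+1}$ depends only on
$x_0,\ldots,x_{j+1}$, and has zero conditional mean given $x_0,\ldots,x_j$.
This settles the case $j\neq k$. For $j=k$, fix $x_0,\ldots,x_j$. An induction
based on~\eqref{E:Strip} shows that the vertices $u_{2j-1}$ and $u'_{2j-1}$ of
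the two strips are distinct. At $x_j$, they are two points of the line
$x_{j-1}$, and $x_{j+1}$ is uniform in the affine plane obtained by removing
this line. Further, $u_{2j+1}$ and $u'_{2j+1}$ are the lines through $x_{j+1}$
in two different parallel classes. They are therefore independent,
and~\eqref{E:Bessel} follows.

Now let $\Av$ denote the average over the finitely many $\Gamma$-orbits of
pointed chambers $c=(u_0,u_1,u_2)$. Put $W=\|f-\bar f\|^2$. This is the average
variance of $f(u_0,\cdot)$ on $\Omega_{u_0u_2}$, so~\eqref{E:Bessel} gives
\[
\Av\Odd_c(f(u_0,\cdot))\leqslant\frac{W}{q+1},\qquad
\Av\Even_c(f(u_0,\cdot))\geqslant\frac{qW}{q+1}.
\]
Forgetting the first vertex of a strip exchanges the parities. Hence
$\Even_c(g)$ is the mean of the numbers $\Odd_{c'}(g|_{\Omega_{u_1u_3}})$ over
the $q$ successors $c'=(u_1,u_2,u_3)$ of~$c$. Each pointed chamber also has $q$
predecessors, which yields
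\[
\Av\Even_c(f(u_1,\cdot))=\Av\Odd_c(f(u_0,\cdot))\leqslant\frac W{q+1}.
\]
By the triangle inequality,
\[
\frac{(\sqrt q-1)^2}{q+1}\,W\leqslant
\Av\int\bigl(f(u_0,\xi)-f(u_1,\xi)\bigr)^2d\nu_{u_0u_2}(\xi)
\leqslant\frac{8Q}{q+1}\,\En(f).
\]
This is~\eqref{E:Poincare}.

Finally, the functions $h\in\Hil$ with $h=\bar h$ form a finite-dimensional
space. If such an $h$ satisfies $\En(h)=0$, then $h(x,\xi)$ does not depend
on~$x$, and is constant on every set~$\Omega_{xy}$. Any two points $\xi,\xi'$
lie in a common set of this form: take $\Omega_{lo}$, where $l$ is a line at
$o$ missing $\xi_1(o)$ and $\xi'_1(o)$. So $h$ is constant. Consequently there
is a $K$ with $\|\bar f\|\leqslant K\En(\bar f)^{1/2}$ whenever $\int f=0$. The
seminorm $\En^{1/2}$ is bounded by the norm, according to~\eqref{E:Energy}, so
\[
\|f\|\leqslant\|f-\bar f\|+K\En(\bar f)^{1/2}
\leqslant(K+1)\|f-\bar f\|+K\En(f)^{1/2}.
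\]
Together with~\eqref{E:Poincare}, this is the desired bound.
\end{proof}

\section{Amplification of densities}\label{S:Ampl}

In this section we show that the density of a persistent set in a sphere can be
raised to the fixed value
\[ \beta=\frac1{144N^3} \]
by a bounded change of the radius.

\begin{thm}\label{T:Ampl}
For every $\eta>0$ there is a constant $K$ with the following property. If
$C\subseteq V$ is persistent and $A_\lambda\one_C(o)\geqslant\eta$, then
$A_\mu\one_C(o)\geqslant\beta$ for some $\mu$ with $|\mu-\lambda|\leqslant K$.
\end{thm}

We first raise the density by passing to a neighborhood $C^{[r]}$, and then
return to $C$ itself. Both steps use the following observation.

\begin{lem}\label{L:Return}
Let $M$ be one of the operators $P^r$ or $A_{(m,0)}A_{(0,m)}$, and $k$ its
kernel. Then $k(x,\gamma x)=k(x,\gamma^{-1}x)$ and
$\sum_\gamma k(x,\gamma x)\geqslant1/N$ for all $x\in V$. Consequently,
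$M\one_C(x)\geqslant1/(2N)$ for any persistent set $C$ and any $x\in C$.
\end{lem}

\begin{proof}
The operators $A_{(m,0)}$ and $A_{(0,m)}$ are transposes of each other. So $k$
is symmetric, and it is $\Gamma$-invariant; this gives the first relation. The
$N\times N$ matrix induced by $M$ on $\Gamma\backslash V$ is symmetric,
stochastic, and positive semidefinite. It thus dominates the projection onto
the constants, and its diagonal entries $\sum_\gamma k(x,\gamma x)$ are at
least $1/N$. For the last assertion, pair each $\gamma$ with its inverse.
\end{proof}

\begin{lem}\label{L:Singular}
For every $\eta>0$ there is an $r$ such that, for all $m\geqslant0$, $x\in V$,
and subsets $C\rightsquigarrow D$ of~$V$,
\[
A_{(m,0)}\one_C(x)\geqslant\eta\quad\Longrightarrow\quad
A_{(m,0)}\one_{D^{[r]}}(x)\geqslant\tfrac13 .
\]
The same holds for the shapes $(0,m)$.
\end{lem}

\begin{proof}
Choose $r$ with $\kappa^r\leqslant\eta/(6N^2)$, and put
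\[
E=\{\xi\in\Omega:\xi_m(x)\in C\},\qquad
E'=\{\xi\in\Omega:\xi_m(x)\in D^{[r]}\}.
\]
We know that $\nu_x(E)\geqslant\eta$, and want $\nu_x(E')\geqslant\frac13$.
Take $\xi\in E$, and $\gamma$ with $d(x,\gamma x)\leqslant r$. By
Lemma~\ref{L:Rays}\eqref{I:Fellow}, the vertex
$\gamma\,\xi_m(x)=(\gamma\xi)_m(\gamma x)$ is within distance $r$ of
$(\gamma\xi)_m(x)$, and likewise for~$\gamma^{-1}$. So $\gamma\xi$ or
$\gamma^{-1}\xi$ lies in~$E'$. Lemma~\ref{L:Return} then yields
\[
\sum\nolimits_\gamma p_r(x,\gamma x)\one_{E'}(\gamma^{-1}\xi)
\geqslant\frac1{2N}\qquad\text{for all }\xi\in E.
\]
Let $\varphi,\varphi'\in\Hil$ be the indicator functions of
$\Gamma(\{x\}\times E)$ and $\Gamma(\{x\}\times E')$. The sum above is
$P^r\varphi'(x,\xi)$. Using Theorem~\ref{T:Gap}, one obtains
\[
\frac{\nu_x(E)}{2N^2}\leqslant\langle\varphi,P^r\varphi'\rangle
\leqslant\frac{\nu_x(E)\nu_x(E')}{N^2}+\kappa^r,
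\]
whence $\nu_x(E')\geqslant\frac12-\frac16$. The last assertion is the dual one.
\end{proof}

\begin{pro}\label{PR:Thicken}
For every $\eta>0$ there is an $r$ such that, for all persistent $C$ and all
$m,n$,
\[
A_{(m,n)}\one_C(o)\geqslant\eta\quad\Longrightarrow\quad
A_{(m,0)}A_{(0,n)}\one_{C^{[r]}}(o)\geqslant\tfrac19 .
\]
\end{pro}

\begin{proof}
Put $f=A_{(0,n)}\one_C$. Lemma~\ref{L:Product} gives
$A_{(m,0)}f(o)\geqslant\eta/2$, so the set $C_1=\{f\geqslant\eta/4\}$ has
density at least $\eta/4$ in $S_{(m,0)}(o)$. The persistence of $C$ implies
$f(y)\leqslant f(\gamma y)+f(\gamma^{-1}y)$, and hence
$C_1\rightsquigarrow D=\{f\geqslant\eta/8\}$. By Lemma~\ref{L:Singular}, the
set $D^{[r_1]}$ has density at least $\frac13$ in $S_{(m,0)}(o)$, for some
$r_1$ depending only on~$\eta$.

For $y\in D^{[r_1]}$, the duals of the first two assertions of
Lemma~\ref{L:Rays} yield
\[ A_{(0,n)}\one_{C^{[r_1]}}(y)\geqslant q^{-2r_1}\eta/8 . \]
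Apply Lemma~\ref{L:Singular} once more, now to the persistent set $C^{[r_1]}$.
One gets $A_{(0,n)}\one_{C^{[r_1+r_2]}}(y)\geqslant\frac13$, with $r_2$
depending only on~$\eta$. So $r=r_1+r_2$ works.
\end{proof}

\begin{pro}\label{PR:Unthicken}
For every $r$ there is a constant $K'$ with the following property. If $C$ is
persistent and $A_{(m,0)}A_{(0,n)}\one_{C^{[r]}}(o)\geqslant1/(9N)$, then
$A_\mu\one_C(o)\geqslant\beta$ for some $\mu$ with $|\mu-(m,n)|\leqslant K'$.
\end{pro}

\begin{proof}
Put $k=(4Q)^r$ and $T=k(r+1)$. We first show that
\begin{align}\label{E:Hit}
P^T\one_C\geqslant\frac1{8N^2}\,\one_{C^{[r]}} .
\end{align}
Start the lazy walk $(Z_j)$ at a vertex of $C^{[r]}$, and let $\tau$ be the
time of its first visit to~$C$. By Lemma~\ref{L:Return} one has
$\Prob(Z_j\in C^{[r]})\geqslant1/(2N)$ for all~$j$. From any vertex of
$C^{[r]}$, the walk reaches $C$ within $r$ steps with probability at
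least~$1/k$. Hence
\[
\Prob(j\leqslant\tau\leqslant j+r)\geqslant
\frac1k\Bigl(\frac1{2N}-\Prob(\tau<j)\Bigr).
\]
Summing over $j=0,\,r+1,\ldots,(k-1)(r+1)$, one gets
$\Prob(\tau\leqslant T)\geqslant1/(2N)-\Prob(\tau\leqslant T)$. So
$\tau\leqslant T$ has probability at least $1/(4N)$. Given this event, $Z_T$
lies in $C$ with probability at least $1/(2N)$, by the Markov property and
Lemma~\ref{L:Return}. This proves~\eqref{E:Hit}.

Now write $A_{(m,0)}A_{(0,n)}P^T=\sum_\mu w_\mu A_\mu$. The hypothesis
and~\eqref{E:Hit} give $\sum_\mu w_\mu A_\mu\one_C(o)\geqslant2\beta$. Choose
$j$ with $4^{-j}\leqslant\beta$, and put $K'=j+T$. By Lemmas~\ref{L:Product}
and~\ref{L:Shapes}\eqref{I:Lip}, the $\mu$ with $|\mu-(m,n)|>K'$ have total
weight at most~$\beta$. One of the remaining $\mu$ is then as desired.
\end{proof}

Theorem~\ref{T:Ampl} follows by combining the two propositions.

\section{Folds}\label{S:Folds}

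So far we have no control over the direction in which the radius changes. To
decrease it, we need elements $\gamma$ such that $\gamma z$ and $\gamma^{-1}z$
are both much closer to $o$ than $z$ is. Kionke and Raimbault~\cite{KR} used
moves of this kind in Bieberbach groups with finite abelianization, where they
are available for every distant~$z$. We will construct them only for special
$z$, and then spread their effect over the whole sphere by a martingale
argument.

\begin{defn}
A \emph{fold} is a triple $(y,v,\gamma)\in V\times V\times\Gamma$, with $y$ of
type~$0$, such that for $s\in\{-1,0,1\}$
\begin{itemize}
\item the shapes $\sigma(y,\gamma^sv)$ are regular;
\item the chamber $c_y(\gamma^sv)$ does not depend on $s$;
\item the chamber $c_v(\gamma^sy)$ does not depend on $s$.
\end{itemize}
Its \emph{shifts} are the vectors $\delta_s=\sigma(y,\gamma^sv)-\sigma(y,v)$.
\end{defn}

\begin{pro}\label{PR:Folds}
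There is a constant $K_0$ such that, for every positive multiple $t$ of~$3$,
some fold satisfies $|\delta_{\pm1}-(-2t,t)|\leqslant K_0$, and some fold
satisfies $|\delta_{\pm1}-(t,-2t)|\leqslant K_0$.
\end{pro}

\begin{proof}
By duality, it suffices to construct the first fold.

Take a sector based at~$o$, and its vertices $a_i$ with $\sigma(o,a_i)=(i,i)$.
There are $1\leqslant i<j$ and $\gamma\in\Gamma$ sending the pair
$(a_i,c_{a_i}(o))$ to $(a_j,c_{a_j}(o))$. Put $a=a_i$. Since
$c_{a_j}(o)=c_{a_j}(a)$, one has $c_a(\gamma^{-1}a)=c_a(o)$. Therefore the
flags
\[ c_a(\gamma a)=(b^+,l^+),\qquad c_a(\gamma^{-1}a)=(b^-,l^-) \]
are opposite. Let $l^0$ be the line at $a$ through $b^+$ and~$b^-$. The lines
$l^+,l^-,l^0$ form a triangle, and cover $3q<Q$ points. Choose a point $b$ on
none of them, and $\xi\in\Omega$ with $\xi_1(a)=b$.

Since $b\notin l^-$, the point $b$ belongs to a flag opposite to $(b^-,l^-)$.
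By (B1), one apartment contains $\gamma^{-1}a$ and the ray from $a$ to~$\xi$,
in opposite sectors based at~$a$. In this apartment one sees that
$\xi_1(\gamma^{-1}a)$ is the point of the flag $c_{\gamma^{-1}a}(a)$. Applying
$\gamma$, one gets $(\gamma\xi)_1(a)=b^+$. Symmetrically,
$(\gamma^{-1}\xi)_1(a)=b^-$.

Let $\ell$ be the line at infinity through $\gamma\xi$ and $\gamma^{-1}\xi$. By
(B3), the line $\ell_1(a)$ contains $b^+$ and~$b^-$. So it equals $l^0$, and
misses~$b$. The vertices $y_0=\ell_t(a)$ and $v_0=\xi_t(a)$ thus satisfy
\[ \sigma(y_0,v_0)=(2t,0), \]
and $y_0$ has type~$0$. On the other hand, the rays from $a$ to $\ell$ and to
$\gamma^{\pm1}\xi$ bound a sector, so
$\sigma(y_0,(\gamma^{\pm1}\xi)_t(a))=(0,t)$. Since
$\gamma^{\pm1}v_0=(\gamma^{\pm1}\xi)_t(\gamma^{\pm1}a)$,
Lemmas~\ref{L:Rays}\eqref{I:Fellow} and~\ref{L:Shapes}\eqref{I:Lip} give
\[ |\sigma(y_0,\gamma^{\pm1}v_0)-(0,t)|\leqslant d(a,\gamma a). \]

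It remains to turn $(y_0,v_0,\gamma)$ into a fold by moving $y_0$ and $v_0$ a
bounded distance. We use the following procedure. Let $w,x_1,x_2,x_3$ be
vertices, and $k\geqslant1$. Move $w$ by the shape $(k,k)$, in a direction
opposite to a direction to $x_1$ and to a direction to~$x_2$; this is possible
by~(B1). By Lemma~\ref{L:Shapes}\eqref{I:Add}, the directions from the new
vertex to $x_1$ and $x_2$ coincide. Move once more by $(k,k)$, opposite to this
common direction and to a direction to~$x_3$. The resulting vertex $w'$ has the
type of~$w$, and $d(w,w')\leqslant4k$. Moreover
$\sigma(x_i,w')\geqslant(k,k)$, and the three chambers $c_{w'}(x_i)$ coincide.

Apply this with $k=5$ to $v_0$ and the three vertices $\gamma^sy_0$, and call
the result~$v$. Then apply it with $k=1$ to $y_0$ and the three vertices
$\gamma^sv$, and call the result~$y$. Since $d(y,y_0)\leqslant4$,
Lemma~\ref{L:Shapes}\eqref{I:Lip} shows that
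$c_v(\gamma^sy)=c_v(\gamma^sy_0)$. So $(y,v,\gamma)$ is a fold, and its shifts
satisfy the required estimate with the constant $d(a,\gamma a)+48$.
\end{proof}

\begin{notation}
We write $u\leqslant z$ if $\sigma(o,z)=\sigma(o,u)+\sigma(u,z)$. By (B2), this
means that $u$ lies in the parallelogram of $o$ and~$z$, so this relation is
transitive. For $\lambda\leqslant\sigma(o,z)$, the unique $u\leqslant z$ in
$S_\lambda(o)$ is denoted by~$z_\lambda$. Again by (B2), if $z$ is uniform in a
sphere around~$o$, then $z_\lambda$ is uniform in $S_\lambda(o)$.
\end{notation}

The group $\Gamma$ acts on folds by $g(y,v,\gamma)=(gy,gv,g\gamma g^{-1})$,
preserving the shifts. The next lemma says that the translates of a fold occur
everywhere.

\begin{lem}\label{L:Everywhere}
Given a fold, there is an integer $L\geqslant1$ with the following property.
For every vertex $u$ of type $0$ with $\sigma(o,u)$ regular, some translate
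$(y,v,\gamma)$ of the fold satisfies, for $s\in\{-1,0,1\}$,
\begin{align}
&u\leqslant\gamma^sv, &&\sigma(u,\gamma^sv)\leqslant(L,L),\label{E:Near}\\
&\sigma(o,\gamma^sv)=\sigma(o,v)+\delta_s,
&&c_{\gamma^sv}(o)=\gamma^sc_v(o).\label{E:Cones}
\end{align}
\end{lem}

\begin{proof}
Consider the pairs $(w,c)$, where $w$ is a vertex of type $0$ and $c$ a chamber
at~$w$. Draw an arrow $(w,c)\to(w',c')$ if $\sigma(w,w')=(1,1)$, the chamber
$c_w(w')$ is opposite to~$c$, and $c'=c_{w'}(w)$. Each pair has $q^4$ outgoing
and $q^4$ incoming arrows. Two pairs with the same $w$ have a common successor,
by~(B1). The type $0$ vertices of two adjacent chambers are equal or have shape
$(1,1)$. So the underlying graph is connected. Its quotient by $\Gamma$ is a
finite connected digraph with equal in- and out-degrees, and is therefore
strongly connected.

Hence a path of bounded length leads from $(u,c_u(o))$ to a pair $(y,c)$, where
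$(y,v,\gamma)$ is a translate of the fold and $c$ is opposite to $c_y(v)$.
Applying Lemma~\ref{L:Shapes}\eqref{I:Add} along this path, one obtains
$u\leqslant y$ and $c=c_y(o)$. Since $c$ is opposite to $c_y(\gamma^sv)$, the
same lemma gives $y\leqslant\gamma^sv$. This proves~\eqref{E:Near} for a
suitable~$L$, and the first part of~\eqref{E:Cones}. It also gives
\[
c_{\gamma^sv}(o)=c_{\gamma^sv}(y)=\gamma^sc_v(\gamma^{-s}y)
=\gamma^sc_v(y)=\gamma^sc_v(o).\qedhere
\]
\end{proof}

\begin{thm}\label{T:Descent}
Given a fold and an $\varepsilon>0$, there is an $R$ such that
\[
A_\lambda\one_C(o)\leqslant
A_{\lambda+\delta_1}\one_C(o)+A_{\lambda+\delta_{-1}}\one_C(o)+\varepsilon
\]
for all persistent sets $C$ and all $\lambda\geqslant(R,R)$.
\end{thm}

\begin{proof}
Take $L$ from Lemma~\ref{L:Everywhere}, put $B=|S_{(L,L)}(o)|$, and choose an
integer $J$ with $3\sqrt{3B/J}\leqslant\varepsilon$. Let $R$ be so large that
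all the coordinates of the three shapes $\lambda_s=\lambda+\delta_s$ exceed
$(J+1)L$. For a vertex $w$ with $\sigma(o,w)\leqslant\lambda_s$, consider the
shadow
\[ U_s(w)=\{z\in S_{\lambda_s}(o): w\leqslant z\}, \]
and let $\rho_s(w)$ be the proportion of its elements that lie in~$C$.

For $z$ uniform in $S_{\lambda_s}(o)$, the variables $\rho_s(z_{(jL,jL)})$,
$1\leqslant j\leqslant J+1$, form a martingale with values in $[0,1]$. The mean
squares of its increments add up to at most~$1$. So there is a $j\leqslant J$
such that, for all three values of~$s$, the increment from $j$ to $j+1$ has
mean square at most $3/J$. For $u\in S_{(jL,jL)}(o)$, put
\[
\omega_s(u)=\max\bigl\{\,|\rho_s(u')-\rho_s(u)|\ :\
u\leqslant u',\ \sigma(u,u')=(L,L)\,\bigr\}.
\]
There are at most $B$ such vertices $u'$, and they are equally likely. Hence
the mean of $\omega_s$ is at most $\sqrt{3B/J}\leqslant\varepsilon/3$. If
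$u\leqslant w$ and $\sigma(u,w)\leqslant(L,L)$, then $U_s(w)$ is a disjoint
union of some of the $U_s(u')$, and so
\begin{align}\label{E:Stable}
|\rho_s(w)-\rho_s(u)|\leqslant\omega_s(u).
\end{align}

Now fix $u\in S_{(jL,jL)}(o)$, and take the translate $(y,v,\gamma)$ provided
by Lemma~\ref{L:Everywhere}. By~\eqref{E:Cones}, the shape
$\mu=\lambda_s-\sigma(o,\gamma^sv)$ does not depend on~$s$; it is regular by
the choice of~$R$. Lemma~\ref{L:Shapes} describes the shadows as
\[
U_s(\gamma^sv)=\{z\in S_\mu(\gamma^sv):
c_{\gamma^sv}(z)\text{ is opposite to }c_{\gamma^sv}(o)\}.
\]
The second part of~\eqref{E:Cones} thus yields
$U_s(\gamma^sv)=\gamma^sU_0(v)$. Since $C$ is persistent, it follows that
\[ \rho_0(v)\leqslant\rho_1(\gamma v)+\rho_{-1}(\gamma^{-1}v). \]
Using~\eqref{E:Near} and~\eqref{E:Stable}, one obtains
$\rho_0(u)\leqslant\rho_1(u)+\rho_{-1}(u)+\sum_s\omega_s(u)$. Averaging over
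$u$ completes the proof.
\end{proof}

\section{Building lattices are not diffuse}\label{S:Main}

We can now run the descent announced in the introduction.

\begin{thm}\label{T:Dense}
There is a radius $R_0$ such that every non-empty persistent set
$C\subseteq V$ contains a vertex at distance at most $R_0$ from~$o$.
\end{thm}

\begin{proof}
We begin by fixing the constants. Let $K$ be given by Theorem~\ref{T:Ampl} for
$\eta=\beta/3$, and $K_0$ by Proposition~\ref{PR:Folds}. Choose a positive
multiple $t$ of $3$ with $t\geqslant4(K+K_0)$, and the two corresponding folds.
Let $R$ be such that Theorem~\ref{T:Descent} holds for both folds, with
$\varepsilon=\beta/3$. None of these choices involves~$C$.

Call a shape $\lambda$ \emph{rich} if $A_\lambda\one_C(o)\geqslant\beta$. Rich
shapes $\lambda\geqslant(R,R)$ exist. Indeed, $o$ lies in the persistent set
$C^{[r]}$ for some~$r$. Lemma~\ref{L:Return} gives
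$A_{(m,0)}A_{(0,m)}\one_{C^{[r]}}(o)\geqslant1/(2N)$ for every~$m$. By
Proposition~\ref{PR:Unthicken}, there is then a rich shape whose distance from
$(m,m)$ is bounded independently of~$m$.

Among the rich shapes $\lambda=(m,n)\geqslant(R,R)$, take one with $m+n$
minimal. Suppose that $m\geqslant R+3t$. By Theorem~\ref{T:Descent} for the
first fold, $C$ has density at least $\beta/3$ in one of the spheres
$S_{\lambda+\delta_{\pm1}}(o)$. Theorem~\ref{T:Ampl} then provides a rich shape
$(m',n')$ with
\[ |(m',n')-(m-2t,\,n+t)|\leqslant K+K_0\leqslant t/4 . \]
It satisfies $m',n'\geqslant R$ and $m'+n'\leqslant m+n-t/2$, contradicting the
minimality. Thus $m<R+3t$, and the second fold gives $n<R+3t$ in the same way.
Since $C$ meets $S_\lambda(o)$, one can take $R_0=2(R+3t)$.
\end{proof}

At this point we drop the standing assumptions on~$\Gamma$.

\begin{thm}\label{T:Main}
Let $\Gamma$ be a group acting properly and cocompactly, by automorphisms, on a
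thick locally finite building of type $\At$.
\begin{enumerate}
\item\label{I:Finite} If $\Gamma$ is torsion-free, then some finite subset of
$\Gamma$ meets every non-empty persistent subset of~$\Gamma$.
\item The group $\Gamma$ is not diffuse, and neither is any of its finite index
subgroups.
\end{enumerate}
\end{thm}

\begin{proof}
\begin{enumerate}
\item The action on the vertices is free, and the type-preserving elements form
a subgroup $\Gamma_0$ of finite index. Take $R_0$ from Theorem~\ref{T:Dense}
for~$\Gamma_0$. If $C\subseteq\Gamma$ is non-empty and persistent, then the set
$Co\subseteq V$ is persistent for $\Gamma_0$ (Remark~\ref{R:Permanence}). So
$C$ meets the finite set $\{g\in\Gamma:d(o,go)\leqslant R_0\}$.
\item A non-trivial finite subgroup has no extremal point, so we may assume
$\Gamma$ to be torsion-free. Then the first assertion and Lemma~\ref{L:Avoid}
show that $\Gamma$ is not diffuse. Its finite index subgroups satisfy the same
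hypotheses.\qedhere
\end{enumerate}
\end{proof}

\begin{cor}\label{C:Quotients}
A torsion-free group $\Gamma$ as in the theorem has no non-trivial diffuse
quotient. In particular, all its actions on the real line by
orientation-preserving homeomorphisms are trivial.
\end{cor}

\begin{proof}
Let $\pi$ map $\Gamma$ onto a non-trivial diffuse group, and let $F$ be the
finite set from Theorem~\ref{T:Main}\eqref{I:Finite}. Lemma~\ref{L:Avoid} gives
a non-empty persistent set disjoint from $\pi(F)$. Its preimage is persistent
and misses~$F$, a contradiction. For the second assertion, recall that the
group $\operatorname{Homeo}^+(\mathbb R)$ is left-orderable, so its subgroups
are diffuse.
\end{proof}

\begin{cor}\label{C:Linear}
There exist finitely presented, torsion-free, residually finite groups, linear
in characteristic zero, which are not virtually diffuse.
\end{cor}

\begin{proof}
The group $\mathrm{SL}_3(\mathbb Q_p)$ contains cocompact lattices~\cite{BH}.
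They act properly and cocompactly on its Bruhat--Tits building, so they are
finitely presented. Being linear, they are residually finite by Malcev's
theorem, and virtually torsion-free by Selberg's lemma. Theorem~\ref{T:Main}
applies to their torsion-free finite index subgroups.
\end{proof}

Our argument does not decide the unique product property. A persistent set
leaves only a choice of sign for each~$\gamma$, which is why the loss in
Theorem~\ref{T:Descent} does not depend on the size of the fold. We know no
consequence of the UPP that could play this role.

\begin{que}
Can a cocompact lattice on a thick building of type $\At$ have the unique
product property?
\end{que}

\begin{thebibliography}{99}

\bibitem{AB} P.~Abramenko and K.~S. Brown.
\emph{Buildings: Theory and Applications}.
Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem{BCL} U.~Bader, P.-E. Caprace, and J.~L\'ecureux.
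On the linearity of lattices in affine buildings and ergodicity of the singular
Cartan flow. \emph{J. Amer. Math. Soc.}, 32:491--562, 2019.

\bibitem{BW} N.~Bengi and D.~T. Wise.
Residually finite groups that do not virtually have the unique product
property. arXiv:2602.11819.

\bibitem{BH} A.~Borel and G.~Harder.
Existence of discrete cocompact subgroups of reductive groups over local
fields. \emph{J. Reine Angew. Math.}, 298:53--64, 1978.

\bibitem{Bow} B.~H. Bowditch.
A variation on the unique product property.
\emph{J. London Math. Soc. (2)}, 62:813--826, 2000.

\bibitem{Bur} M.~Burger.
Kazhdan constants for $\mathrm{SL}(3,\Z)$.
\emph{J. Reine Angew. Math.}, 413:36--67, 1991.

\bibitem{CMSZ} D.~I. Cartwright, A.~M. Mantero, T.~Steger, and A.~Zappa.
Groups acting simply transitively on the vertices of a building of type $\At$,
I and II. \emph{Geom. Dedicata}, 47:143--166 and 167--223, 1993.

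\bibitem{CM} D.~I. Cartwright and W.~M{\l}otkowski.
Harmonic analysis for groups acting on triangle buildings.
\emph{J. Austral. Math. Soc. Ser. A}, 56:345--383, 1994.

\bibitem{Del} T.~Delzant.
Sur l'anneau d'un groupe hyperbolique.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 324:381--384, 1997.

\bibitem{DH} B.~Deroin and S.~Hurtado.
Non left-orderability of lattices in higher rank semi-simple Lie groups.
arXiv:2008.10687.

\bibitem{Ess} J.~Essert.
A geometric construction of panel-regular lattices for buildings of types $\At$
and $\widetilde C_2$. \emph{Algebr. Geom. Topol.}, 13:1531--1578, 2013.

\bibitem{Gar} G.~Gardam.
A counterexample to the unit conjecture for group rings.
\emph{Ann. of Math. (2)}, 194:967--979, 2021.

\bibitem{KR} S.~Kionke and J.~Raimbault.
On geometric aspects of diffuse groups. With an appendix by N.~Dunfield.
\emph{Doc. Math.}, 21:873--915, 2016.

\bibitem{LSW} J.~L\'ecureux, M.~de~la Salle, and S.~Witzel.
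Strong property (T), weak amenability and $\ell^p$-cohomology in
$\At$-buildings. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 57, 2024.

\bibitem{LWM} P.~Linnell and D.~Witte Morris.
Amenable groups with a locally invariant order are locally indicable.
\emph{Groups Geom. Dyn.}, 8:467--478, 2014.

\bibitem{MS} I.~Mian and S.~Siddique.
A machine-checked proof that Gardam's $\At$ lattice does not have unique
products. arXiv:2609.22380.

\bibitem{Ng} A.~Ng.
Virtual first Betti number of GGS groups. arXiv:2505.23269.

\bibitem{Par1} J.~Parkinson.
Buildings and Hecke algebras. \emph{J. Algebra}, 297:1--49, 2006.

\bibitem{Par2} J.~Parkinson.
Spherical harmonic analysis on affine buildings.
\emph{Math. Z.}, 253:571--606, 2006.

\bibitem{Parreau} A.~Parreau.
Immeubles affines: construction par les normes et \'etude des isom\'etries.
In \emph{Crystallographic Groups and Their Generalizations}, Contemp. Math.
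262, pages 263--302. Amer. Math. Soc., 2000.

\bibitem{Wit} D.~Witte.
Arithmetic groups of higher $\mathbb Q$-rank cannot act on $1$-manifolds.
\emph{Proc. Amer. Math. Soc.}, 122:333--340, 1994.

\bibitem{WM} D.~Witte Morris.
Non-left-orderability of lattices in higher-rank semisimple Lie groups (after
Deroin and Hurtado). Preprint, 2024.

\end{thebibliography}

\end{document}
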